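\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\Pc{\widetilde{\mathbb P}}
\newcommand\ac{\alpha_{\mathrm c}}
\newcommand\La{\Lambda}
\newcommand\De{\Delta}
\newcommand\de{\delta}
\newcommand\ga{\gamma}
\newcommand\eps{\epsilon}
\newcommand\lra{\leftrightarrow}
\newcommand\sm{\setminus}
\newcommand\es{\varnothing}
\newcommand\pd{\partial}
\DeclareMathOperator{\cp}{cap}

\title[Critical intensities of loop soups]{Critical intensities of loop soups\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

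\begin{document}

\begin{abstract}
The critical intensity $\ac$ for percolation of the random walk loop soup on $\ZZ^d$ is shown to satisfy $\ac>\frac12$ for every $d\ge3$. It therefore differs from the critical intensity on the associated cable graph. The cases of principal interest are $d=3,4$.

The proof is an enhancement argument, performed once on each length-scale. Its constants are uniform in the scale because of a three-point inequality for the sign clusters of the Gaussian free field.

It follows that the Brownian loop soup in $\RR^3$ has only bounded clusters at some intensities greater than $\frac12$.
\end{abstract}
\maketitle

\section{Strict inequalities for loop percolation}\label{sec:1}

Give each rooted nearest-neighbour loop of $\ZZ^d$ of length $n\ge2$ the mass $n^{-1}(2d)^{-n}$, and let $\mu$ be the induced measure on unrooted loops. The \emph{loop soup} with intensity $\alpha$ is the Poisson process with intensity measure $\alpha\mu$, and its law is written $\PP_\alpha$. An edge is open if some loop traverses it, and infinite open clusters appear at a critical intensity $\ac=\ac(\ZZ^d)$. We assume throughout that $d\ge3$.

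The model was studied by Le Jan and Lemaire \cite{LJL}, and by Chang and Sapozhnikov \cite{CS}. Lupu \cite{L} embedded it in a loop soup on the \emph{cable graph}, in which each edge is replaced by a line segment. At $\alpha=\frac12$, the cable clusters are the sign clusters of a Gaussian free field, and they are finite. Hence
\begin{equation}\label{eq:weak}
\ac(\ZZ^d)\ge\tfrac12.
\end{equation}
This leads to two questions.
\begin{itemize}
\item[(a)] Is $\frac12$ the critical intensity of the cable graph?
\item[(b)] Is the inequality \eqref{eq:weak} strict?
\end{itemize}
Chang, Du, and Li \cite{CDL} answered (a) affirmatively. Our concern is with (b).

The cable model is an enhancement of the lattice model, in that it opens a positive density of further edges. This fact alone does not force the critical point to move: on the discrete half-plane, the critical intensity is exactly $\frac12$ (see \cite{L2}). Strict inequality for large $d$ follows from the asymptotics of \cite{CS}. The (non-)coincidence of critical parameters on $\ZZ^d$ with $d>4$, and on trees, is the subject of recent work of Betz, Drewitz, Klippel, and M\"onch \cite{BDKM}, and we claim no priority for the strict inequality in those dimensions. For $d=3$, Cai and Ding \cite{CD2} proved that the clusters of the Brownian loop soup at intensity $\frac12$ have smaller dimension than the cable clusters. That is a comparison at a single intensity. To the best of our knowledge, (b) has remained open for $d=3,4$.

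Write $\Pc$ for the law of the cable model at intensity $\frac12$ (see Section \ref{ssec:cable}), and $S\lra T$ for the event that some vertex of $S$ is joined to some vertex of $T$. The main result compares all such connection probabilities.

\begin{theorem}\label{main}
Let $d\ge3$. There exists $\eps=\eps(d)>0$ such that
\[
\PP_{\frac12+\eps}(S\lra T)\le \Pc(S\lra T)\qquad\text{for all finite }S,T\subset\ZZ^d.
\]
\end{theorem}

\begin{corollary}\label{cor}
For every $d\ge3$, we have $\ac(\ZZ^d)>\frac12$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $S=\{0\}$, and let $T$ be the boundary of $[-n,n]^d$. Since the cable clusters are finite, $\Pc(S\lra T)\to0$ as $n\to\infty$. Thus $\ac\ge\frac12+\eps$.
\end{proof}

Since $\eps$ does not depend on $S$ and $T$, one may pass to the scaling limit. The Brownian loop soup \cite{LW} with intensity $\alpha$ is the Poisson process with intensity measure $\alpha\iint t^{-1}p_t(x,x)P^t_{x,x}\,dt\,dx$, where $p_t$ is the heat kernel and $P^t_{x,x}$ is the law of a Brownian bridge. Two loops are in the same cluster if they are joined by a finite chain of intersecting loops. In the half-plane, its critical intensity is $\frac12$ (see \cite{SW}, and \cite{L2} for the normalization).

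\begin{theorem}\label{thm:bm}
Let $\alpha\le\frac12+\eps(3)$. Almost surely, every cluster of the Brownian loop soup in $\RR^3$ with intensity $\alpha$ is bounded.
\end{theorem}

We comment next on the method. We use the enhancement method of Aizenman and Grimmett \cite{AG}, as do Grimmett and Li \cite{GL} in their comparison of a plane graph with its matching graph. They interpolate between the two graphs by means of auxiliary sites, each of which wires together the vertices of a face. They then convert one kind of pivotal object into another by splicing a finite path between the two clusters concerned. The delicate step is to attach this path to clusters of arbitrary shape.

Our argument has a similar outline, though no theorem of \cite{GL} is used. The part of the auxiliary sites is played by \emph{links}, each of which wires together the surplus loops of a given size and location. A pivotal link of diameter $r$ is exchanged for a cable cluster, attached to the two existing clusters by two small loops. The new difficulty is that $r$ is unbounded. We show that it suffices to add the small loops with intensity of order $r^{1-d/2}$, whatever the shapes of the two clusters. These intensities are summable over geometric scales precisely when $d>2$.

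Two further ideas are borrowed. The removal of one scale at a time, with a remainder passed to larger scales, is in the spirit of the interpolation of Duminil-Copin, Goswami, Rodriguez, and Severo \cite{DGRS}. The three-point inequality, Lemma \ref{lem:three}, is proved with the exploration martingale of Lupu and Werner \cite{LuW} and Ding and Wirth \cite{DW}. It has the same form as an inequality of Gladkov \cite{Gl} for Bernoulli percolation.

Section \ref{sec:2} contains notation and the known results that we use. Links are introduced in Section \ref{sec:3}, and the estimates for cable clusters are in Section \ref{sec:4}. Theorems \ref{main} and \ref{thm:bm} are proved in Sections \ref{sec:5} and \ref{sec:6}, respectively.

\section{Notation and known results}\label{sec:2}

\subsection{Random walk}
The letters $c$, $C$ denote positive constants that depend only on $d$ and may change from line to line. We write $|\cdot|$ for the supremum norm, which is used for diameters, and $\operatorname{dist}$ for graph-distance. Let $\La_s(w)=\{x\in\ZZ^d:|x-w|\le s\}$.

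The \emph{weight} of a path with $n\ge0$ steps is $(2d)^{-n}$. The $\mu$-mass of an unrooted loop is at most the weight of any one of its rooted versions. Let $P_x$ be the law of simple random walk from $x$. The Green function $G_D(x,y)$ is the total weight of the paths from $x$ to $y$ within $D$, and $G=G_{\ZZ^d}$. For finite $F$, let $e_F(x)$ be the probability that the walk from $x\in F$ never returns to $F$, and let $\cp(F)=\sum_{x\in F}e_F(x)$.

The following facts are standard (see \cite{LL}). Capacity is increasing, and
\begin{gather*}
G(x,y)\le C(1+|x-y|)^{2-d},\qquad \cp(\La_s(w))\le C(1+s)^{d-2},\\
\sum_{y\in F}G(x,y)e_F(y)=P_x(\text{hit }F).
\end{gather*}
For $F\subseteq\La_s(w)$,
\begin{align}
P_x(\text{hit $F$ before leaving }\La_{2s}(w))&\ge cs^{2-d}\cp(F),
&& x\in\La_s(w),\ s\ge1,\label{eq:hit}\\
\sum_{x\in F}P_x(\text{leave $\La_{2s}(w)$ before returning to }F)&\le C\cp(F),
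&& s\ge0.\label{eq:esc}
\end{align}
The first holds by a last-exit decomposition, since $G_{\La_{2s}(w)}\ge cs^{2-d}$ on $\La_s(w)^2$. The second holds since a walk started outside $\La_{2s}(w)$ avoids $\La_s(w)$ with probability at least $c$.

\subsection{The cable model}\label{ssec:cable}
Take the loop soup with intensity $\frac12$, together with the following independent variables:
\begin{itemize}
\item a mean-one exponential holding time for each visit of each loop to a vertex,
\item a gamma variable $\zeta_x$, with shape $\frac12$ and scale $1$, for each vertex $x$,
\item a mean-one exponential variable $\xi_e$ for each edge $e$.
\end{itemize}
Let $\ell_x$ be the sum of $\zeta_x$ and all holding times at $x$. In the \emph{cable model}, the edge $e=\langle x,y\rangle$ is open if either some loop traverses it, or $\xi_e<d^{-1}\sqrt{\ell_x\ell_y}$.

The model \emph{on} a set $D$ is defined likewise, using only the loops and edges contained in $D$. Its set of open edges is increasing in $D$. It is also increasing in the loops, the $\zeta_x$, and the $-\xi_e$, and the Harris inequality applies to increasing functions of these variables.

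\begin{theorem}[Lupu \cite{L}]\label{thm:L}
Let $D$ be a finite subset of $\ZZ^d$, or $\ZZ^d$ itself.
\begin{itemize}
\item[(a)] Let $\phi$ be the Gaussian free field on the cable graph, with zero boundary values at the vertices outside $D$, and with covariance $G_D$ on $D$. The cable model on $D$ may be coupled with $\phi$ in such a way that $\ell_x=\frac12\phi_x^2$, and its clusters are the traces on $D$ of the components of $\{\phi\ne0\}$.
\item[(b)] Vertices $x,y\in D$ are in the same cluster with probability
\[
\frac2\pi\arcsin\frac{G_D(x,y)}{\sqrt{G_D(x,x)G_D(y,y)}}.
\]
In particular, this probability lies between $cG_D(x,y)$ and $G_D(x,y)$.
\item[(c)] All clusters are almost surely finite.
\end{itemize}
\end{theorem}

\subsection{Depletion}
Fix a loop $\ga_0$ whose vertex-set is $\{x:\operatorname{dist}(0,x)\le2\}$, and let $\ga_v=v+\ga_0$. Given $t:\ZZ^d\to[0,\frac12\mu(\ga_0)]$, the \emph{$t$-depleted model} is defined as the cable model, except that the number of copies of $\ga_v$ has mean $\frac12\mu(\ga_0)-t(v)$. Reducing $t$ amounts to adding an independent Poisson process of such loops. We recover the cable model when $t\equiv0$. The next lemma concerns the other end of this interpolation.

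\begin{lemma}\label{lem:start}
There exists $t_*>0$ such that, for constant $t\le t_*$, the open edges of the $t$-depleted model stochastically dominate those of $\PP_{1/2}$.
\end{lemma}

\begin{proof}
Let $n$ be the number of vertices of $\ga_0$. Write each $\zeta_x$ as a sum of $n$ independent, identically distributed gamma variables, and each $\xi_e$ as the minimum of $n$ independent exponential variables with mean $n$. Allot to each $v$ one such share from every vertex and every edge of $\ga_v$, using no share twice. Let $O_v$ be the event that the vertex-shares of $v$ all exceed $1$, and its edge-shares are all less than $1/d$.

The $O_v$ are independent of each other and of the loops, and they have a common probability $p>0$. On $O_v$, all edges of $\ga_v$ are open. If $t\le p$, these edges dominate those of the missing copies of the $\ga_v$. We take $t_*=\min\{p,\frac12\mu(\ga_0)\}$.
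\end{proof}

\begin{lemma}\label{lem:markov}
Consider the $t$-depleted model on a finite set $D$, and let $U\subseteq D$. Condition on the states of the edges that meet $U$, and suppose all edges between $U$ and $D\sm U$ are closed. The configuration on $D\sm U$ is then stochastically dominated by the $t$-depleted model on $D\sm U$.
\end{lemma}

\begin{proof}
Condition further on the loops that meet $U$ and their holding times, on the $\zeta_x$ with $x\in U$, and on the $\xi_e$ for edges meeting $U$. No loop meets both $U$ and $D\sm U$, so the configuration on $D\sm U$ is that generated by the remaining variables. These are conditioned only on upper bounds for certain $\ell_y$. This is a decreasing event, and the Harris inequality gives the claim.
\end{proof}

\section{Two classes of small links}\label{sec:3}

A \emph{link} is a random finite subset of $\ZZ^d$, possibly empty. When a link is added to a model, all its vertices are declared to be joined to each other. Links are always independent of one another and of the model.

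We need a measure of the ease with which two sets may be joined. Fix a centre $o\in\ZZ^d$ and an even integer $r\ge2$, and write $\La_R=\La_R(o)$. For disjoint finite sets $A$, $B$, let
\begin{equation}\label{eq:D}
D=\{v\in\La_{2r}:\operatorname{dist}(v,A\cup B)\ge2\}.
\end{equation}
For $x,y\in\La_{2r}$, let $g(x,y)=G_D(x,y)$ if $x,y\in D$, and $g(x,y)=1_{\{x=y\}}$ otherwise. For real $R\in[r,2r]$, let $A_R=\{v\in\La_R:\operatorname{dist}(v,A)\le2\}$, define $B_R$ similarly, and set
\[
W(R)=\sum_{x\in A_R}\sum_{y\in B_R}g(x,y).
\]

\begin{definition}
A link $H$ is \emph{$\eta$-small at $(o,r)$} if $\PP(H\ne\es)\le\eta$ and, for all disjoint finite $A$, $B$,
\[
\PP(H\text{ meets both $A$ and }B)\le\eta r^{2-d}W(r).
\]
\end{definition}

For $\beta\in[0,1]$, the link $J(o,r,\beta)$ is defined as follows. With probability $1-\beta$ it is empty. Otherwise, it is the union of the ranges of two independent random walks, started uniformly in $\La_{2r}(o)$ and killed on leaving $\La_{4r}(o)$.

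\begin{lemma}\label{lem:links}
There exists $C_0=C_0(d)$ such that the following hold.
\begin{itemize}
\item[(a)] Let $\Gamma$ be a set of loops in $\La_{r/2}(o)$, each with diameter at least $r/64$, and let $\eps\le1$. The set of vertices visited by a Poisson process with intensity $\eps\mu|_\Gamma$ is $C_0\eps$-small at $(o,r)$.
\item[(b)] If $|o-o'|\le2r$, then $J(o,r,\beta)$ is $C_0\beta$-small at $(o',16r)$.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{passage} is a path from $A_r$ to $B_r$ that either has no steps or lies in $D$. The total weight of the passages is $W(r)$.

Every path in $\La_r$ from $A$ to $B$ contains a passage. To see this, let $w$ be its first vertex within graph-distance $1$ of $B$. If $\operatorname{dist}(w,A)\le2$, then $w$ is itself a passage. Otherwise, let $w'$ be the last vertex before $w$ within graph-distance $1$ of $A$. The portion strictly between $w'$ and $w$ is a passage.

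By counting passages and their reversals, we have for any measure $\nu$ on $\La_r$ that
\begin{equation}\label{eq:both}
\sum_v\nu(v)P_v(\text{meet $A$ and $B$ before leaving }\La_r)\le 2W(r)\max_x\sum_v\nu(v)G(v,x).
\end{equation}
Take $\nu=e_{A\cap\La_{r/2}}$, for which the maximum is at most $1$. By \eqref{eq:hit},
\begin{equation}\label{eq:prod}
\cp(A\cap\La_{r/2})\cp(B\cap\La_{r/2})\le Cr^{d-2}W(r).
\end{equation}

(a) A loop of $\Gamma$ that meets $A$ and $B$ may be cut into an arc from $A$ to $B$ and an arc from $B$ to $A$. One arc has diameter at least $r/128$, and the other contains a passage or a reversed passage, from $x$ to $y$ say. The remainder of the loop is a path from $y$ to $x$ that visits some $w$ with $|w-x|\ge r/256$. By the strong Markov property, such paths have total weight at most $Cr^{2-d}$. Therefore,
\begin{equation}\label{eq:l1}
\mu(\ga\in\Gamma:\ga\text{ meets $A$ and }B)\le Cr^{2-d}W(r).
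\end{equation}
We claim also that, for any set $F$,
\begin{equation}\label{eq:l2}
\mu(\ga\in\Gamma:\ga\text{ meets }F)\le Cr^{2-d}\cp(F\cap\La_{r/2}).
\end{equation}
On cutting $F\cap\La_{r/2}$ into boundedly many pieces, we may assume that $F\subseteq\La_{r/2}\cap\La_s(w)$ with $s=\lfloor r/300\rfloor$. No loop of $\Gamma$ is contained in $\La_{2s}(w)$. Root the loop at its last visit to $F$ before some exit from this box, and split it at that exit. The first part is controlled by \eqref{eq:esc}, and the second contributes a factor at most $Cr^{2-d}$. This proves \eqref{eq:l2}.

By \eqref{eq:l2} with $F=\La_{r/2}$, the link is non-empty with probability at most $C\eps$. If it meets both $A$ and $B$, then either one loop meets both, or two distinct loops meet one each. The first event is bounded by \eqref{eq:l1}, and the second by \eqref{eq:l2} and \eqref{eq:prod}.

(b) We use \eqref{eq:both} and \eqref{eq:prod} at $(o',16r)$, noting that $\La_{4r}(o)\subseteq\La_{8r}(o')$. The uniform law $\nu$ on $\La_{2r}(o)$ satisfies $\sum_v\nu(v)G(v,x)\le Cr^{2-d}$ for all $x$. Thus \eqref{eq:both} gives the required bound for the event that one walk meets both sets. Furthermore, each walk meets a set $F$ with probability at most $Cr^{2-d}\cp(F\cap\La_{8r}(o'))$, so that \eqref{eq:prod} gives it for the event that the walks meet one set each.
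\end{proof}

\section{Some estimates for cable clusters}\label{sec:4}

Throughout this section, $o$, $r$, $A$, $B$, $D$, $g$ are as in Section \ref{sec:3}. When considering a model on $D$, we regard each vertex of $\La_{2r}\sm D$ as a cluster of size one. Let
\[
\De(x,y,z)=\sqrt{g(x,y)g(y,z)g(z,x)}.
\]
Let $\pd$ be the set of vertices of $\La_{2r}$ that either lie outside $D$ or have a neighbour in $\ZZ^d\sm D$. Note that $A_{2r}\cup B_{2r}\subseteq\pd$. A walk at a vertex of $\pd\cap D$ leaves $D$ at its next step with probability at least $1/(2d)$, whence
\begin{equation}\label{eq:row}
\sum_{z\in\pd}g(v,z)\le2d,\qquad v\in\La_{2r}.
\end{equation}

\subsection{A three-point inequality}

\begin{lemma}\label{lem:three}
Let $x,y,z\in D$, and let $K$ be the cluster of $x$ in the cable model on $D$. Then
\[
\EE\bigl[G_D(y,z)-G_{D\sm K}(y,z)\bigr]\le4\De(x,y,z),\qquad
\PP(y,z\in K)\le2\pi\De(x,y,z).
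\]
\end{lemma}

By monotonicity, both bounds hold also for depleted models. The second extends trivially to all $x,y,z\in\La_{2r}$.

\begin{proof}
Let $L=\sqrt{G_D(y,z)}$, which we may assume is positive. Take $\phi$ as in Theorem \ref{thm:L}(a). By symmetry, we may condition on $\phi_x>0$. Explore the component of $x$ in $\{\phi>0\}$ at unit speed along the cables. Let $K_u$ be the closed set explored by time $u$, and $\mathcal F_u$ the information so obtained. The exploration ends within a bounded time.

We use the strong Markov property of $\phi$, as in \cite{DW,LuW}. Given $\mathcal F_u$, the field off $K_u$ is the harmonic extension of its values on $K_u$, plus a free field vanishing on $K_u$. This has three consequences.
\begin{itemize}
\item[(i)] For $v\in D$, $M_u(v)=\EE(\phi_v\mid\mathcal F_u)$ is a continuous, non-negative martingale, with $M_0(v)=\phi_xG_D(x,v)/G_D(x,x)$ and $M_\infty(v)=\phi_v1_{\{v\in K\}}$.
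\item[(ii)] The conditional covariance $V_u$ of $\phi_y$ and $\phi_z$ satisfies $0\le V_u\le L^2$ and $V_\infty\le G_{D\sm K}(y,z)$.
\item[(iii)] With $Y_u=\sqrt{M_u(y)M_u(z)}$, the process $Y_u^2+V_u$ is a martingale with mean $L^2$.
\end{itemize}
By concavity, $Y$ is a supermartingale. Let $\sigma$ be the first time at which $Y\ge L$, or the end of the exploration if there is no such time. We claim that
\begin{equation}\label{eq:stop}
\EE(Y_\infty^2\mid\mathcal F_\sigma)\le2LY_\sigma+2Y_0^2.
\end{equation}
If $Y$ never reaches $L$, then $Y_\infty^2=Y_\sigma^2\le LY_\sigma$. Otherwise, the left side is at most $Y_\sigma^2+L^2$, by (ii) and (iii). This equals $2LY_\sigma$ if $Y_0<L$, by continuity, and it is at most $2Y_0^2$ if $Y_0\ge L$.

Let $b^2=G_D(x,y)G_D(x,z)/G_D(x,x)$. This is the weight of the paths in $D$ from $y$ to $z$ that visit $x$, so that $b\le L$. Now $\EE Y_0^2=b^2$ and $\EE Y_\sigma\le\EE Y_0\le b$. By \eqref{eq:stop},
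\[
\EE Y_\infty^2\le4bL\le4\De(x,y,z).
\]
The first claim follows, since $\EE Y_\infty^2=L^2-\EE V_\infty$. Finally, $Y_\infty^2=2\sqrt{\ell_y\ell_z}\,1_{\{y,z\in K\}}$, and the Harris inequality gives
\[
\EE Y_\infty^2\ge\EE|\phi_y|\,\EE|\phi_z|\,\PP(y,z\in K)\ge\frac2\pi\PP(y,z\in K).\qedhere
\]
\end{proof}

\subsection{The effect of depletion}

\begin{lemma}\label{lem:dep}
Let $\tau_t(x,y)$ be the probability that $x,y\in\La_{2r}$ are in the same cluster of the $t$-depleted model on $D$, where $t$ is constant. Then
\[
\tau_t(x,y)\ge cg(x,y)-Ct\sum_{z\in\pd}\De(x,y,z).
\]
\end{lemma}

\begin{proof}
We may assume $x,y\in D$. By Theorem \ref{thm:L}(b), it suffices to show that $-\tau_s'(x,y)\le C\sum_{z\in\pd}\De(x,y,z)$ for $0<s<t$, where the derivative is in $s$.

By Russo's formula for Poisson processes, $-\tau_s'(x,y)$ is the sum, over $v$ with $\ga_v\subseteq D$, of the probability that $x$ and $y$ are not joined but become so when a copy of $\ga_v$ is added. This addition affects only edges with an endvertex in $\ga_v$. Let $K$ be the cluster of $x$, and let $N(K)$ be the set of vertices of $D\sm K$ from which $K$ can be reached in at most six steps within $D$. Then $-\tau_s'(x,y)$ is at most $C$ times the mean number of vertices of $N(K)$ that are joined to $y$. By Lemma \ref{lem:markov} and Theorem \ref{thm:L}(b),
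\[
-\tau_s'(x,y)\le C\,\EE\sum_{w\in N(K)}G_{D\sm K}(y,w).
\]
Consider a walk from $y$, stopped on leaving $D\sm K$. Each visit to $N(K)$ is followed, with probability at least $(2d)^{-6}$, by arrival in $K$ within six steps. At most six visits can be so followed. Hence the last sum is at most a constant multiple of
\[
P_y(\text{hit $K$ before leaving }D)=\sum_{z\in D}P_z(\text{first step leaves }D)\bigl[G_D(y,z)-G_{D\sm K}(y,z)\bigr].
\]
Only $z\in\pd$ contribute, and Lemma \ref{lem:three} completes the proof.
\end{proof}

\subsection{Summation over triangles}
Let
\[
\Sigma(R)=\sum_{x\in A_R}\sum_{y\in B_R}\sum_{z\in\pd}\De(x,y,z),\qquad Z=\cp(A_{2r})\cp(B_{2r}).
\]
The point of the next lemma is that it requires no regularity of $A$ or $B$.

\begin{lemma}\label{lem:sum}
If $W(r)>0$, there exists $R\in[r,2r)$ such that
\[
\Sigma(R)\le C\Bigl(r^{d/2-1}+\sqrt{Z/W(r)}\Bigr)W(R).
\]
\end{lemma}

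\begin{proof}
We begin with two general inequalities. First, for $F\subseteq\pd\cap\La_s(w)$,
\begin{equation}\label{eq:flux}
\sum_{x\in F}\ \sum_{z\in\pd\sm\La_{2s}(w)}g(x,z)\le C\cp(F).
\end{equation}
To see this, split a path from $x$ to $z$ at its first exit from $\La_{2s}(w)$, and at its last visit to $F$ before that exit. The initial and final parts, summed over $x$ and $z$, contribute at most $2d$ each, by \eqref{eq:row}. The middle part is bounded by \eqref{eq:esc}.

Secondly, for $f:\pd\to[0,\infty)$,
\begin{equation}\label{eq:schur}
\sum_{x,z\in\pd}\sqrt{g(x,z)f(x)f(z)}\le Cr^{d/2-1}\sum_{x\in\pd}f(x).
\end{equation}
The terms with $x=z$ contribute at most $C\sum f$. For the terms with $2^i\le|x-z|<2^{i+1}$, tile $\ZZ^d$ by boxes $\La_s(w)$ with $s=\lfloor2^{i-2}\rfloor$. If $x\in\La_s(w)$, then $z\in\La_{2^{i+2}}(w)\sm\La_{2s}(w)$. By the Cauchy--Schwarz inequality and \eqref{eq:flux}, the terms with $x$ in this tile contribute at most
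\[
C2^{i(d/2-1)}\sum_{v\in\pd\cap\La_{2^{i+2}}(w)}f(v).
\]
The enlarged boxes have bounded overlap. Sum over the tiles, and then over $i$ with $2^i\le4r$. Since $d>2$, we obtain \eqref{eq:schur}.

Let $R_j=(2-2^{-j})r$, and choose $j\ge0$ to maximize $4^{-dj}W(R_j)$. With $R=R_j$ and $R'=R_{j+1}$, we have
\begin{equation}\label{eq:pick}
W(R')\le4^dW(R),\qquad 4^{dj}W(r)\le W(R).
\end{equation}
We divide $\Sigma(R)$ according to the position of $z$.

\smallskip\noindent{\bf Suppose $z\in\La_{R'}$.}
Since $R'<2r$, all neighbours of $z$ lie in $\La_{2r}$, and hence $z\in A_{R'}\cup B_{R'}$. For the terms with $z\in A_{R'}$, apply \eqref{eq:schur} with $f=g(\cdot,y)1_{A_{R'}}$, and sum over $y\in B_R$. The total is at most $Cr^{d/2-1}W(R')$. The terms with $z\in B_{R'}$ are treated symmetrically. By \eqref{eq:pick}, this case contributes at most $Cr^{d/2-1}W(R)$.

\smallskip\noindent{\bf Suppose $z\notin\La_{R'}$.}
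Let $h(x)=\sum_{z\in\pd\sm\La_{R'}}g(x,z)$. Cover $\La_R$ by at most $C2^{dj}$ boxes $\La_s(w)$ that meet it, where $s=\lfloor(R'-R)/4\rfloor$. Each satisfies $\La_{2s}(w)\subseteq\La_{R'}$. By \eqref{eq:flux},
\[
\sum_{x\in A_R}h(x)\le C2^{dj}\cp(A_{2r}),
\]
and similarly for $B$. By two applications of the Cauchy--Schwarz inequality, this case contributes at most
\[
\sum_{x\in A_R}\sum_{y\in B_R}\sqrt{g(x,y)h(x)h(y)}\le C2^{dj}\sqrt{W(R)Z}.
\]
By \eqref{eq:pick}, $2^{dj}\le\sqrt{W(R)/W(r)}$, and the lemma follows.
\end{proof}

\subsection{Splicing}
Colour each vertex of $\La_{2r}$ red with probability $1-e^{-\de}$, and blue with the same probability. All these choices are independent of each other and of the model, and a vertex may have both colours. A cluster of the model on $D$ is called a \emph{splice} if it contains a red vertex of $A_{2r}$ and a blue vertex of $B_{2r}$.

\begin{lemma}\label{lem:splice}
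There exist $a_0,c_0\in(0,t_*)$, depending only on $d$, such that the following holds. If the constants $\de$ and $t$ satisfy
\begin{equation}\label{eq:hyp}
0<\de\le t\le a_0r^{1-d/2},\qquad t^2Z\le a_0^2W(r),
\end{equation}
then the $t$-depleted model on $D$ has a splice with probability at least $c_0\min\{1,\de^2W(r)\}$.
\end{lemma}

\begin{proof}
Assume $W(r)>0$, and take $R$ from Lemma \ref{lem:sum}. Let $N$ be the number of splices. For a cluster $K$, let $a_K$ and $b_K$ be its numbers of vertices in $A_R$ and $B_R$. Since $(1-e^{-u})(1-e^{-v})\ge uv(1-u-v)$ for $u,v\ge0$,
\[
\EE N\ge\de^2\,\EE\sum_Ka_Kb_K-\de^3\,\EE\sum_Ka_Kb_K(a_K+b_K).
\]
The first expectation on the right is at least $cW(R)-Ct\Sigma(R)$, by Lemma \ref{lem:dep}. The second is at most $C\Sigma(R)$, by Lemma \ref{lem:three}. By \eqref{eq:hyp} and Lemma \ref{lem:sum},
\[
\de\Sigma(R)\le t\Sigma(R)\le Ca_0W(R).
\]
For sufficiently small $a_0$, we conclude that $\EE N\ge c\de^2W(R)\ge c\de^2W(r)$.

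Let $q=\PP(N\ge1)$. Reveal the clusters and their colours one at a time, in a fixed order of the vertices, until $k$ splices have been found. The existence of a splice among the remaining vertices is an increasing event. By Lemma \ref{lem:markov} and monotonicity in the domain, its conditional probability is at most $q$. Thus $\PP(N\ge k)\le q^k$ for all $k$, whence $q\ge\EE N/(1+\EE N)$. The claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:5}

Fix finite sets $S$ and $T$. The following proposition permits the removal of one link, in return for a little of the depletion and a much smaller link on the next scale.

\begin{proposition}\label{prop:swap}
There exist $\eta_0,C_1>0$, depending only on $d$, such that the following holds. Let $0<a\le a_0$, $0<\eta\le\eta_0$, and $|o-o'|\le2r$, and set $\de=\sqrt{\eta/c_0}\,r^{1-d/2}$. Suppose
\[
2\de\le t(v)\le ar^{1-d/2},\qquad v\in\La_{2r}(o).
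\]
Consider the $t$-depleted model on $\ZZ^d$ with finitely many links, one of which, $H$, is $\eta$-small at $(o,r)$. There is a link $H'$, which is $C_1a^2\eta$-small at $(o',16r)$, such that the probability of $S\lra T$ does not decrease when $H$ is replaced by $H'$ and $t$ is reduced by $2\de$ on $\La_{2r}(o)$.
\end{proposition}

We show first that this implies the theorem.

\begin{proof}[Proof of Theorem \ref{main} (assuming Proposition \ref{prop:swap})]
Choose $a\in(0,a_0]$ with $17^d\sqrt{C_1}\,a\le\frac12$. Then choose $\eps\in(0,1)$ such that
\begin{equation}\label{eq:eps}
C_0\eps\le\eta_0,\qquad 4\cdot17^d\sqrt{C_0\eps/c_0}\le\tfrac12a.
\end{equation}
For $k\ge1$, let $r_k=16^k$ and $t_k=ar_k^{1-d/2}$. Note that $t_1\le t_*$ and $t_{k+1}\le\frac14t_k$. The points of $\frac14r_k\ZZ^d$ are called \emph{$k$-centres}. Give each $k$-centre a \emph{parent}, namely a nearest $(k+1)$-centre. The parent is within distance $2r_k$, and no centre is the parent of more than $17^d$ others.

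The soup with intensity $\frac12+\eps$ is the union of independent soups with intensities $\frac12$ and $\eps$. Assign each loop with diameter in $[r_k/64,r_k/4)$, by a fixed rule, to a $k$-centre $o$ within distance $r_k/8$ of one of its vertices. The loop then lies in $\La_{r_k/2}(o)$. Let $H_{k,o}$ be the set of vertices visited by the loops of the $\eps$-soup assigned to $(k,o)$. These links are independent, and $H_{k,o}$ is $C_0\eps$-small at $(o,r_k)$ by Lemma \ref{lem:links}(a).

Any connection from $S$ to $T$ uses only finitely many loops. By Lemma \ref{lem:start}, it therefore suffices to prove the following: for every finite family $\mathcal H$ of these links, the probability of $S\lra T$ in the $t_1$-depleted model with links $\mathcal H$ is at most $\Pc(S\lra T)$.

We proceed in stages, none of which decreases this probability. At the start of Stage $k$, the depletion is the constant $t_k$, and every link is attached to a $j$-centre for some $j\ge k$. During the stage, we apply Proposition \ref{prop:swap} in turn to each link attached to a $k$-centre $o$, with $r=r_k$ and with $o'$ the parent of $o$. The new link is attached to $o'$. At the end of the stage, we reduce the depletion everywhere to $t_{k+1}$.

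It must be checked that enough depletion is available. The parameter $\eta$ of a link is multiplied by $C_1a^2\le\frac14$ at each replacement, so it never exceeds $\eta_0$. Let $s_k$ be the maximum, over $k$-centres, of the sum of $\sqrt\eta$ over the links attached to that centre at the start of Stage $k$. Then $s_1\le\sqrt{C_0\eps}$, and
\[
s_{k+1}\le\sqrt{C_0\eps}+17^d\sqrt{C_1}\,as_k\le\sqrt{C_0\eps}+\tfrac12s_k.
\]
Hence $s_k\le2\sqrt{C_0\eps}$ for all $k$. A given vertex lies in $\La_{2r_k}(o)$ for at most $17^d$ $k$-centres $o$. By \eqref{eq:eps}, the replacements of Stage $k$ reduce its depletion by at most
\[
2\cdot17^ds_kc_0^{-1/2}r_k^{1-d/2}\le\tfrac12t_k.
\]
Thus the hypotheses of the proposition hold at every step, and the depletion remains above $t_{k+1}$ until the end of the stage.

Suppose $\mathcal H$ involves only scales $k\le k_0$. After Stage $k\ge k_0$, there remain $|\mathcal H|$ links, each non-empty with probability at most $4^{k_0-k}\eta_0$. The depleted model is dominated by the cable model, so the probability of $S\lra T$ is at most
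\[
\Pc(S\lra T)+|\mathcal H|4^{k_0-k}\eta_0.
\]
Let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:swap}]
The \emph{base model} is the $t$-depleted model together with all the links other than $H$. Let $A$ and $B$ be the sets of vertices joined in the base model to $S$ and $T$, respectively. They are almost surely finite, by Theorem \ref{thm:L}(c).

The old model is the base model together with $H$. The new model is the base model together with $H'$ and, for each $v\in\La_{2r}(o)$, two independent Poisson numbers of copies of $\ga_v$, each with mean $\de$. Call $v$ red if the first number is non-zero, and blue if the second is. We take $H'=J(o,r,C_2a^2\eta)$, with $C_2$ to be chosen, and we take $\eta_0\le\min\{c_0,1/C_2\}$. By Lemma \ref{lem:links}(b), $H'$ is as required, with $C_1=C_0C_2$.

If $A\cap B\ne\es$, then $S\lra T$ in both models. We therefore condition on disjoint values of $A$ and $B$. In the old model, $S\lra T$ if and only if $H$ meets both sets. This has conditional probability at most
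\begin{equation}\label{eq:old}
\eta\min\{1,r^{2-d}W(r)\}.
\end{equation}
We show that the conditional probability in the new model is at least \eqref{eq:old}. Let $\bar t=ar^{1-d/2}$.

\smallskip\noindent{\bf Suppose $\bar t^2Z>a_0^2W(r)$.}
By \eqref{eq:hit}, each of the two walks in the definition of $H'$ hits $A_{2r}$ with probability at least $cr^{2-d}\cp(A_{2r})$. It then reaches $A$ within two further steps, without leaving $\La_{4r}(o)$, with probability at least $(2d)^{-2}$. The same holds for $B$. Hence $H'$ meets both sets with probability at least
\[
cC_2a^2\eta r^{4-2d}Z\ge cC_2a_0^2\eta r^{2-d}W(r).
\]
We choose $C_2$ so that $cC_2a_0^2\ge1$.

\smallskip\noindent{\bf Suppose $\bar t^2Z\le a_0^2W(r)$.}
The conditioning event is determined by the links of the base model and the states of the edges that meet $A\cup B$. No such edge has an endvertex in the set $D$ of \eqref{eq:D}. The event is therefore independent of the loops contained in $D$, and of the variables $\zeta_x$, $\xi_e$ of the vertices and edges of $D$. These generate the $t$-depleted model on $D$. Its open edges are open in the base model, and it dominates the $\bar t$-depleted model on $D$.

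A red vertex $x\in A_{2r}$ is joined to $A$ by the loop $\ga_x$, and a blue vertex of $B_{2r}$ is joined likewise to $B$. Any splice therefore joins $A$ to $B$ in the new model. By Lemma \ref{lem:splice}, a splice exists with conditional probability at least
\[
c_0\min\{1,\de^2W(r)\}=\min\{c_0,\eta r^{2-d}W(r)\}.
\]
Since $\eta\le c_0$, this is at least \eqref{eq:old}.
\end{proof}

\section{The Brownian loop soup}\label{sec:6}

In this section $d=3$, and $\La_n=\La_n(0)$. Two further known results are used.
\begin{itemize}
\item[A.] (Cai and Ding \cite{CD1}.) For $1\le n<m$, the $\Pc$-probability that $\La_n$ is joined to the boundary of $\La_m$ is at most $C(n/m)^{1/2}$.
\item[B.] (Sapozhnikov and Shiraishi \cite{SS}.) Rescale the rooted lattice soup by $N^{-1}$ in space and $(3N^2)^{-1}$ in time. Retain the loops with root in a given cube and duration in a given compact subinterval of $(0,\infty)$. As $N\to\infty$, this finite point process converges in law, for the uniform topology on loops, to the corresponding part of the Brownian soup with the same intensity.
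\end{itemize}
Uniform convergence does not in itself preserve intersections, and we must exclude near misses. The argument for this is of a standard type.

\begin{lemma}\label{lem:miss}
Fix $0<s<s'<\infty$. Let $X$, $Y$ be independent random walk loops in $\ZZ^3$, with given roots and given even lengths in $[sN^2,s'N^2]$. The probability that their ranges are disjoint but within distance $\theta N$ tends to $0$ as $N\to\infty$ and then $\theta\to0$, uniformly in the roots and lengths.
\end{lemma}

\begin{proof}
By time-reversal, it suffices to treat a close approach of the first halves of the loops. By the local limit theorem, the law of the first three quarters of a loop has bounded density with respect to that of simple random walk. We may therefore take $X$, $Y$ to be simple random walks, and bound the probability that their first halves come within $\theta N$ while their first three quarters are disjoint. Off an event of vanishing probability, the first half of $X$ stays within $N/\theta$ of its root, and the third quarter of each walk has diameter exceeding $20\sqrt\theta N$.

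Cover the region within $N/\theta$ of the root of $X$ by $C\theta^{-6}$ boxes $\La_{\theta N}(w)$. Let $\rho_i=2^i\theta N$ and $m=\lfloor\frac12\log_2(1/\theta)\rfloor$. After the first visit of $X$ to $\La_{\theta N}(w)$, consider for $1\le i\le m$ its piece between the exits from $\La_{\rho_i}(w)$ and $\La_{\rho_{i+1}}(w)$. Call this piece \emph{thick} if its capacity is at least $b\rho_i$.

Given $\beta>0$, there exists $b>0$ such that, for large $N$, each piece is thick with conditional probability at least $1-\beta$ given the past. Indeed, with probability at least $1-\beta/2$ it has at least $n=\lceil b'\rho_i^2\rceil$ steps, where $b'=b'(\beta)>0$. Its capacity is then at least $n^2/\sum_{j,k}G(X_j,X_k)$, the sum being over its first $n$ steps, and this sum has mean at most $Cn^{3/2}$. Markov's inequality gives the assertion.

The probability that some visited box has fewer than $m/2$ thick pieces is thus at most $C\theta^{-6}2^m\beta^{m/2}$. Fix $\beta$ so small that this tends to $0$ with $\theta$.

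Condition on an $X$ with none of the above defects. When $Y$ first comes within $\theta N$ of the first half of $X$, it lies in $\La_{\rho_1}(w)$ for some box visited by that half. The $m$ pieces for this $w$ belong to the first three quarters of $X$. If the $i$th piece is thick then, by \eqref{eq:hit}, $Y$ hits it between its exits from $\La_{\rho_i}(w)$ and $\La_{\rho_{i+3}}(w)$ with conditional probability at least $cb$. Hence $Y$ leaves $\La_{\rho_{m+3}}(w)$ without meeting any piece with probability at most $(1-cb)^{m/6}$, which tends to $0$. Since $\rho_{m+3}\le8\sqrt\theta N$, this exit occurs within the first three quarters of $Y$, off the event excluded above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bm}]
For an integer $R\ge2$, let $p_R$ be the probability that a finite chain of intersecting Brownian loops joins $(-1,1)^3$ to the complement of $[-R,R]^3$. Let $\kappa>0$. We may restrict the roots and durations as in B in such a way that a chain exists with probability at least $p_R-\kappa$.

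Let $\theta>0$. By B, for large $N$ the following holds with probability at least $p_R-2\kappa$: some sequence of retained lattice loops leads from $\La_N$ to the complement of $\La_{RN}$, with consecutive loops within distance $\theta N$ of each other. The mean number of pairs of retained loops is bounded in $N$. By Lemma \ref{lem:miss}, if $\theta$ is small and $N$ is large, then with probability at least $1-\kappa$ every pair within distance $\theta N$ intersects.

Therefore, $\La_N$ is joined to the boundary of $\La_{RN}$ with $\PP_\alpha$-probability at least $p_R-3\kappa$. By Theorem \ref{main} and A, $p_R\le CR^{-1/2}$. On letting $R\to\infty$, we find that almost surely no unbounded cluster meets $(-1,1)^3$. The theorem follows by translation-invariance.
\end{proof}

\end{document}
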